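\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HZ}{H\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\Tmf}{\mathit{Tmf}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\MString}{\mathit{MString}}
\newcommand{\MStringP}{\mathit{MStringP}}
\newcommand{\BString}{\mathit{BString}}
\newcommand{\bstring}{\mathit{bstring}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\Pic}{\mathrm{Pic}}
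\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\ssl}{\mathrm{sl}_1}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Periodic string bordism and topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $E_\infty$ string orientation of $\TMF$ extends to $576$-periodic string bordism, with the periodicity class mapping to $\Delta^{24}$. We also determine the strict units of $\TMF$ and the torsion in its strict Picard group. As an application, the quotients $\tmf/\Delta^{24k}$ are shown to be $E_\infty$ ring spectra.
\end{abstract}

\maketitle

\section{Introduction}

A Thom spectrum becomes periodic when one admits virtual vector bundles of non-zero rank. Additively the result is a wedge of suspensions, but its commutative multiplication remembers how the symmetric groups permute the suspension coordinates. Sagave and Schlichtkrull \cite{SS} keep track of this by treating the rank as part of the $E_\infty$ structure on $\Z\times BO$. An $E_\infty$ space over $\Z\times BO$ then has a graded $E_\infty$ Thom spectrum. An $R$-orientation of its rank zero part produces a graded $R$-algebra $RP$, a wedge of suspensions of $R$, which is the target of their graded Thom isomorphism.

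If $R$ is already periodic, one would like to fold $RP$ back onto $R$ by an $E_\infty$ map. This is the same as extending the orientation over the periodic Thom spectrum. For complex bordism, Hahn and Yuan \cite[Question~2]{HY} asked when this is possible, and Lawson \cite[Problem~1.3.7]{La} proposed the study of such coherent gradings under the name of $E_\infty^d$ structures.

The purpose of this paper is to solve the extension problem for the spectrum $\TMF$ of topological modular forms. This spectrum has period $576$, given by the unit $\Delta^{24}$, and Ando, Hopkins and Rezk \cite{AHR} constructed an $E_\infty$ map $\MString\to\tmf\to\TMF$ realizing the Witten genus. Throughout, $\sigma$ denotes any such map. We shall see that string bordism has a periodic version
\[
\MStringP_d\simeq\bigvee_{n\in\Z}\Sigma^{dn}\MString
\]
as a graded $E_\infty$ Thom spectrum exactly when $24$ divides $d$. Its periodicity class is a power $t^{d/24}$ of a class $t$ of degree $24$. The following theorem is proved in Section~\ref{sec:TMF}.

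\begin{theorem}\label{thm:main}
The orientation $\sigma$ extends to a map of $E_\infty$ ring spectra
\[
\MStringP_d\to\TMF
\]
if and only if $576$ divides $d$. For $d=576$, every extension takes $t^{24}$ to $\Delta^{24}$.
\end{theorem}

The divisibility condition is clearly necessary, so the point is that nothing else obstructs the extension.

\subsection{Strict units and strict Picard elements}
For an $E_\infty$ ring spectrum $R$ we write
\[
\cU(R)=[\HZ,\gl R]\qquad\text{and}\qquad \cP(R)=[\HZ,\pic R]
\]
for the groups of \emph{strict units} and \emph{strict Picard elements}. An $E_\infty^d$ structure on $R$ is a strict Picard element whose underlying invertible module is $\Sigma^dR$. The graded algebra $RP$ associated with $\sigma$ is classified by an element $\lambda\in\cP(\TMF)$ with underlying module $\Sigma^{24}\TMF$. The existence statement in Theorem~\ref{thm:main} says that $24\lambda=0$, and the extensions form a torsor under $\cU(\TMF)$.

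\begin{theorem}\label{thm:strict}
The spectrum $\TMF$ has the following properties.
\begin{enumerate}
\item It admits an $E_\infty^d$ structure if and only if $24$ divides $d$.
\item The torsion subgroup of $\cP(\TMF)$ is cyclic of order $24$, generated by $\lambda$.
\item The group $\cU(\TMF)$ is an $\F_2$-vector space with a basis indexed by the odd powers $j,j^3,j^5,\dots$ of the $j$-invariant.
\end{enumerate}
\end{theorem}

Thus the two factors in $576=24\cdot24$ have different origins. The first comes from the Postnikov tower of $ko$. The second is the order of $\lambda$, which is detected in the fourth cohomology of the automorphism groups of the supersingular curves at $2$ and $3$.

\subsection{Applications to connective topological modular forms}
The ambiguity in Theorem~\ref{thm:strict}(3) is exactly what is needed to make the orientation regular at the cusp. Let $\MStringP_{576}^{\geq0}$ be the wedge of the non-negative summands. In Section~\ref{sec:cusp} we prove the following.

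\begin{theorem}\label{thm:connective}
The orientation $\MString\to\tmf$ extends to an $E_\infty$ map $\MStringP_{576}^{\geq0}\to\tmf$ taking $t^{24}$ to $\Delta^{24}$.
\end{theorem}

\begin{corollary}\label{cor:rings}
For every $k\geq1$, the cofiber $\tmf/\Delta^{24k}$ admits the structure of an $E_\infty$ $\tmf$-algebra. There is also an $E_\infty$ $\TMF$-algebra with homotopy ring $(\pi_*\TMF)[t]/(t^{24}-\Delta^{24})$, where $|t|=24$.
\end{corollary}

\subsection{Relation to earlier work}
Periodic $E_\infty$ complex orientations were constructed by Hahn and Yuan \cite{HY} for $2$-adic forms of $K$-theory, by Senger \cite{Se} for Lubin--Tate spectra of height at most two, and by Burklund, Schlank and Yuan \cite{BSY} for Lubin--Tate spectra over algebraically closed fields. For $KO$, the low-degree part of the Picard spectrum and the spin orientation have been described through superalgebras \cite{AS,Ar}. Strict Picard spectra were computed by Carmeli \cite{Ca} for the sphere and in \cite{BSY} for the Lubin--Tate spectra just mentioned. To our knowledge no periodic $E_\infty$ orientation of $\TMF$ has been constructed before, either integrally or after completion at $2$ or $3$.

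The graded point of view is that of \cite{SS}. The method of analyzing $\gl\TMF$ through logarithms is due to \cite{AHR,Re}, and the computation of \cite{BSY} is an essential input at the supersingular points. The calculation in Section~\ref{sec:Tate} is related to the compatibility of the sigma orientation with power operations \cite{AHS04,Ga}. Fourth cohomology classes of finite groups were used to study invertible modules over higher real $K$-theories in \cite{BGHS}.

\subsection{Organization}
Section~\ref{sec:periodic} introduces periodic string bordism and the obstruction class. Section~\ref{sec:log} attaches a logarithm to this class, and Section~\ref{sec:Tate} shows that the logarithm vanishes. In Section~\ref{sec:TMF} we prove that the logarithms detect the obstruction, and deduce Theorems~\ref{thm:main} and~\ref{thm:strict}. Section~\ref{sec:cusp} treats the connective case.

\section{Periodic string bordism}\label{sec:periodic}
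We first decide which periods are possible, and then turn the extension problem into the vanishing of a single class.

\subsection{Graded Thom spectra}
A map of connective spectra $f\colon w\to\pic R$ has a Thom spectrum $Mf$, the colimit of the associated diagram of $R$-modules on $\Omega^\infty w$. It is an $E_\infty$ $R$-algebra graded by $\pi_0w$. For an $E_\infty$ $R$-algebra $A$, the space of algebra maps $Mf\to A$ is the space of nullhomotopies of $w\to\pic A$ \cite[Theorem~3.5 and Lemma~3.15]{AB}. We apply this to maps $w\to ko\to\pic\,\mathbb S$. These are the graded Thom spectra for which \cite{SS} gives models in orthogonal spectra; only the colimit description is used below.

The integral homology of $\HZ$ in degrees $0,\dots,4$ is $\Z,0,\Z/2,0,\Z/6$, and it is finite in all positive degrees. Hence $H^5(\HZ;\Z)=\Z/6$, and for an abelian group $A$ we have
\begin{equation}\label{eq:HZ}
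H^s(\HZ;A)=0,\quad A[2],\quad A/2,\quad A[6]\qquad\text{for } s=1,2,3,4.
\end{equation}
Write $\bstring=\tau_{\geq8}ko$, so that $ko/\bstring=\tau_{\leq4}ko$. A spectrum over $ko$ with connected cover $\bstring$ and $\pi_0=\Z$ is the same as a map $\HZ\to\tau_{\leq4}ko$. Let $\rho$ be the real regular representation of $C_p$.

\begin{lemma}\label{lem:24}
The degree homomorphism $[\HZ,\tau_{\leq4}ko]\to\Z$ is injective with image $24\Z$.
\end{lemma}
\begin{proof}
The obstructions to lifting through the Postnikov tower lie in the groups $H^2(\HZ;\Z/2)$, $H^3(\HZ;\Z/2)$ and $H^5(\HZ;\Z)$, of orders $2$, $2$ and $6$. So the index of the image divides $24$.

Suppose that there is a map of degree $d$. The $C_p$-power operation on the point $\mathbb R^d$ of $\Omega^\infty ko$ classifies the bundle $d\rho$ on $BC_p$. Its image in $\Omega^\infty\tau_{\leq4}ko$ factors through the discrete space $\Z$, so $d\rho$ admits a string structure. For $p=2$ the vanishing of $w_1$, $w_2$ and $w_4$ gives $8\mid d$. For $p=3$ the vanishing of $p_1$ gives $3\mid d$.

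For injectivity it suffices to see that $[\HZ,\tau_{\geq1}\tau_{\leq4}ko]=0$. By \eqref{eq:HZ} the only possible contribution is the class $Sq^2\in H^2(\HZ;\pi_2ko)$. It is hit by $H^0(\HZ;\pi_1ko)$, because the $k$-invariant joining these groups is $Sq^2$.
\end{proof}

\begin{definition}
Fix a map $\iota\colon\HZ\to\tau_{\leq4}ko$ of degree $24$. For $d=24k>0$, let $w_d$ be the pullback of $ko\to\tau_{\leq4}ko$ along $k\iota$, and let $\MStringP_d$ be its Thom spectrum.
\end{definition}

A point of $\Omega^\infty w_{24}$ over $\mathbb R^{24}$ determines a unit $t\in\pi_{24}\MStringP_{24}$. It is well defined up to sign, so $t^{24}$ is canonical. The evident map identifies $\pi_*\MStringP_{24k}$ with the subring $(\pi_*\MString)[t^{\pm k}]$ of $\pi_*\MStringP_{24}$.

\begin{proposition}\label{prop:lambda}
An $E_\infty$ map $\MString\to R$ determines a map $\lambda\colon\HZ\to\pic R$ with $\lambda(1)=\Sigma^{24}R$. The space of its extensions to $\MStringP_{24k}$ is the space of nullhomotopies of $k\lambda$.
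\end{proposition}
\begin{proof}
The given map is a nullhomotopy of $ko\to\pic R$ on $\bstring$, that is, a factorization through $\tau_{\leq4}ko$. Let $\lambda$ be the composite of this factorization with $\iota$. The claim follows from the cofiber sequence $\bstring\to w_{24k}\to\HZ$.
\end{proof}

In particular $M\lambda\simeq R\wedge_{\MString}\MStringP_{24}$, which is the algebra $RP$ of \cite{SS} in this situation. The grading on $M=\MStringP_d$ gives an $E_\infty$ diagonal $\delta\colon M\to M\wedge\Z_+$. Given an extension $f\colon M\to R$ and a strict unit $v\colon\Sigma^\infty_+\Z\to R$, we get a new extension
\begin{equation}\label{eq:twist}
v\cdot f\colon M\xrightarrow{\delta}M\wedge\Z_+\xrightarrow{f\wedge v}R\wedge R\to R.
\end{equation}
The maps $\delta$ and $f$ induce a Thom isomorphism $R\wedge_{\MString}M\simeq R\wedge\Z_+$ of $E_\infty$ $R$-algebras. Hence $\cU(R)$ acts simply transitively on the homotopy classes of extensions, if there are any.

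\subsection{The obstruction class}
Let $\ssl R=\tau_{\geq1}\gl R$, and put
\[
\cU_1(R)=[\HZ,\ssl R],\qquad\cO(R)=[\HZ,\Sigma\ssl R].
\]
By \eqref{eq:HZ}, evaluation at $1$ embeds $\Map(\HZ,\tau_{\leq1}\pic R)$ as a union of components of $\Omega^\infty\tau_{\leq1}\pic R$. This gives a natural exact sequence
\begin{equation}\label{eq:exact}
0\to\cU_1(R)\to\cU(R)\to(\pi_0R)^\times\xrightarrow{\partial}\cO(R)\to\cP(R)\to\Pic(R).
\end{equation}
It also shows that a trivialization $u$ of the module $\mu(1)$ determines a lift of a map $\mu\colon\HZ\to\pic R$ to $\Sigma\ssl R$. We denote the class of this lift by $\ob(\mu,u)\in\cO(R)$. It is natural in $R$, and it satisfies
\[
\ob(k\mu,u^k)=k\ob(\mu,u),\qquad\ob(\mu,xu)=\ob(\mu,u)+\partial x.
\]
It vanishes if and only if $\mu$ has a nullhomotopy inducing $u$. So for a unit $u\in\pi_{24k}R$, the class $\ob(k\lambda,u)$ vanishes if and only if there is an extension taking $t^k$ to $u$.

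\begin{lemma}\label{lem:arithmetic}
Suppose that the torsion subgroup of each $\pi_iR$ has finite exponent and that $\pi_1R$ is torsion. Then $\cU_1(R)\to\prod_p\cU_1(R^\wedge_p)$ is bijective and $\cO(R)\to\prod_p\cO(R^\wedge_p)$ is injective.
\end{lemma}
\begin{proof}
The first hypothesis gives $(\ssl R)^\wedge_p\simeq\ssl(R^\wedge_p)$. The fiber of $\ssl R\to\prod_p(\ssl R)^\wedge_p$ is the rational spectrum $Y=F(H\Q,\ssl R)$. We have $[\HZ,Y]=\pi_0Y=\Ext(\Q,\pi_1R)=0$ and $[\HZ,\Sigma Y]=\pi_{-1}Y=0$.
\end{proof}

\section{Logarithms of obstruction classes}\label{sec:log}
In this section we fix a prime $p$ and recall two results on spectra of units. We use them to define a logarithm on $\cO(R)$ and to analyze rings that resemble $KO$.

\subsection{Localizations of units}\label{subsec:units}
The Bousfield--Kuhn functor gives natural equivalences $L_{K(n)}\gl R\simeq L_{K(n)}R$ for $n\geq1$. In particular there is a logarithm $\ell\colon\gl R\to L_{K(1)}R$. If $R$ is $K(1)$-local, then $R^0(X)$ carries an operation $\theta$ for which $\psi(x)=x^p+p\theta(x)$ is a ring homomorphism \cite{Ho}. If moreover $\pi_0R$ is torsion free and $X$ is a finite complex, then Rezk's formula \cite[Theorem~1.9]{Re} states that
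\begin{equation}\label{eq:Rezk}
\ell(x)=\sum_{k\geq1}(-1)^k\frac{p^{k-1}}{k}\Bigl(\frac{\theta(x)}{x^p}\Bigr)^k\qquad\text{for }x\in R^0(X)^\times.
\end{equation}

The second result is \cite[Theorem~4.11]{AHR}: if $R$ is $E(n)$-local, then the fiber of $\gl R\to L_n\gl R$ has torsion homotopy groups, and these vanish in degrees above $n$. Suppose that $R$ is also $p$-complete, and let $Z$ be the cofiber of $\ssl R\to L_{K(1)\vee\dots\vee K(n)}\gl R$. Completing at $p$, we obtain that
\begin{equation}\label{eq:discrepancy}
\pi_iZ=0\text{ for }i>n+2,\qquad\text{and }\pi_{n+2}Z\text{ is torsion free}.
\end{equation}

Now let $X$ be a spectrum with $\pi_iX=0$ for $i\leq0$. Let $f\colon X\to Y$ be a map with cofiber $Z$, and assume that $F(\HZ,Y)=0$. This holds if $Y$ is local with respect to $K(1)\vee K(2)$. Then $F(\HZ,Z)\simeq F(\HZ,\Sigma X)$ and $\pi_0Z=\pi_0Y$, so evaluation at $1$ defines a homomorphism
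\[
f_\sharp\colon[\HZ,\Sigma X]\cong[\HZ,Z]\to\pi_0Y.
\]

\begin{definition}
The \emph{logarithm} $e_p\colon\cO(R)\to\pi_0L_{K(1)}R$ is $\ell_\sharp$ for the map $\ell\colon\ssl R\to L_{K(1)}R$.
\end{definition}

It is natural in $R$. Since $\ell$ extends to $\gl R$, we have $e_p(\partial x)=\pm\ell(x)$ for $x\in(\pi_0R)^\times$, with a sign that depends only on conventions.

\begin{lemma}\label{lem:formal}
Suppose that $f$ as above is an isomorphism on $\pi_i$ for $i\geq2$. Then there are natural isomorphisms $[\Sigma\HZ,X]\cong\ker\pi_1f$ and $[\HZ,X]\cong\coker\pi_1f$. The kernel of $f_\sharp$ is killed by $2$.
\end{lemma}
\begin{proof}
We have $\pi_iZ=0$ for $i>2$, $\pi_2Z=\ker\pi_1f$ and $\pi_1Z=\coker\pi_1f$. Thus $[\Sigma\HZ,X]=[\Sigma^2\HZ,Z]=\pi_2Z$. The $2$-skeleton of $\HZ$ is the cone on $\eta$, so $[\HZ,X]=[\Sigma\HZ,Z]$ is the kernel of $\eta\colon\pi_1Z\to\pi_2Z$. This map is zero, because $\pi_1Y\to\pi_1Z$ is onto and $\pi_2Y\to\pi_2Z$ is zero. By \eqref{eq:HZ}, the kernel of $f_\sharp$ is a quotient of $H^2(\HZ;\pi_2Z)$.
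\end{proof}

\subsection{Rings of real type}
We say that a $K(1)$-local $E_\infty$ ring $S$ is of \emph{real type} if $A=\pi_0S$ is torsion free, $\pi_3S=0$, and $\pi_iS$ is free of rank one over $A/2$ on $\eta^i$ for $i=1,2$. For odd $p$ this means that $\pi_1S=\pi_2S=0$. Write $\wp(a)=a+a^2$ for the Artin--Schreier operator on $A/2$.

\begin{proposition}\label{prop:real}
If $S$ is of real type, then $\ell\colon\ssl S\to S$ is an isomorphism on $\pi_i$ for $i\geq2$, and it is given by $\wp$ on $\pi_1$. Consequently
\[
[\Sigma\HZ,\ssl S]\cong\ker\wp,\qquad\cU_1(S)\cong\coker\wp,
\]
and the kernel of $e_p$ on $\cO(S)$ is killed by $2$.
\end{proposition}
\begin{proof}
For $i\geq4$ we use \eqref{eq:discrepancy} with $n=1$, and for $i=3$ there is nothing to prove. It remains to treat $p=2$ and $i=1,2$.

Regard $y\in\pi_iS$ as a class of square zero in the $S$-cohomology of the $i$-sphere. Then $\theta(1+y)=\theta(y)-y$, so \eqref{eq:Rezk} gives $\ell(1+y)=y-\theta(y)$. The product rule
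\[
\theta(ab)=a^2\theta(b)+b^2\theta(a)+2\theta(a)\theta(b)
\]
shows that $\theta(a\eta^i)=a^2\theta(\eta^i)$ for $a\in A$. Applied to the two copies of $\eta$ on the torus, it also shows that $\theta(\eta^2)=0$. Hence $\ell$ is the identity on $\pi_2$.

The class $1+\eta\in\pi_1\gl S$ comes from $\pi_2ko$. It is therefore annihilated by $\eta$, since $\pi_3ko=0$. Multiplication by $\eta$ is injective on $\pi_1S$, so $\ell(1+\eta)=0$ and $\theta(\eta)=\eta$. Thus $\ell(1+a\eta)=\wp(a)\eta$. The remaining claims follow from Lemma~\ref{lem:formal}.
\end{proof}

\section{The discriminant in Tate $K$-theory}\label{sec:Tate}
Here we show that the logarithms of the obstruction vanish after $q$-expansion. The reason is that the product formula for $\Delta$ matches the one for the Witten genus.

\subsection{Tate $K$-theory}
Hill and Lawson \cite[Section~5 and Appendix~A]{HL} construct an $E_\infty$ algebra $KO[[q]]$ over $KO\wedge\N_+$, as the limit of the truncated polynomial algebras on $q$. They obtain an equivalence of $E_\infty$ rings
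\begin{equation}\label{eq:cusp-square}
\Tmf\simeq\TMF\times_{KO((q))}KO[[q]],
\end{equation}
in which the maps realize $q$-expansion. Here $\tmf=\tau_{\geq0}\Tmf$.

Fix $p$ and let $K=KU((q))^\wedge_p$. Then $\pi_0K=\Z((q))^\wedge_p$ and $\psi(a(q))=a(q^p)$. With $\beta$ the Bott class, we write $\Delta$ for the unit $\Delta(q)\beta^{12}\in\pi_{24}K$, where $\Delta(q)=q\prod_{n\geq1}(1-q^n)^{24}$.

A complex vector bundle $V$ of rank $r$ with a $BU\langle6\rangle$-structure has two Thom classes in $K$-cohomology: the class $U_\sigma$ defined by $\sigma$, and the usual class $U_{KU}$. They are related by
\begin{equation}\label{eq:Witten}
\frac{U_\sigma}{U_{KU}}=\prod_{n\geq1}\frac{\Lambda_{-q^n}(V\oplus\overline V)}{(1-q^n)^{2r}}.
\end{equation}
Rationally, this is what it means for $\sigma$ to realize the Witten genus. The identity holds integrally because the homology of $BU\langle6\rangle$ is torsion free and even \cite{AHS01}, so that $K^0(BU\langle6\rangle)$ embeds in rational cohomology.

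\subsection{The power operation on the periodicity class}
Let
\[
A=L_{K(1)}(K\wedge_{\MString}\MStringP_{24}),\qquad x=t/\Delta\in\pi_0A.
\]
Then $\pi_0A=\Z((q))[x^{\pm1}]^\wedge_p$.

\begin{proposition}\label{prop:Frobenius}
The unit $\psi(x)/x^p$ has finite order.
\end{proposition}
\begin{proof}
Let $P$ be the total $C_p$-power operation. It takes $\pi_dA$ to the $A$-cohomology of the Thom spectrum of $d\rho$ over $BC_p$, and it is multiplicative. We have $A^0(BC_p)=R(C_p)\otimes\pi_0A$. If $\chi$ denotes evaluation of characters at a generator of $C_p$, then $\chi P(a)=\psi(a)$ for $a\in\pi_0A$; see \cite{At,Ho}.

The class $P(t^k)$ is obtained by passing to Thom spectra from the power operation on a point of $\Omega^\infty w_{24}$. After translation to the identity component, this power operation is a class $y_k=ky_1$ in $\widetilde{\bstring}{}^0(BC_p)$. It defines a string structure on $24k\rho$, and
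\[
P(t^k)=U_\sigma\,t^{kp},
\]
where $U_\sigma$ is the Thom class of that structure.

Put $V=12k\rho\otimes\mathbb C$. The reduced cohomology groups of $BC_p$ with coefficients in $\tau_{\leq4}ku$ and $\tau_{\leq4}ko$ are finite. So for sufficiently divisible $k$, the bundle $V$ has a $BU\langle6\rangle$-structure inducing $y_k$. Fix such a $k$. The eigenvalues of a generator on $\rho\otimes\mathbb C$ are the $p$th roots of unity, so \eqref{eq:Witten} gives
\[
\chi(U_\sigma/U_{KU})=\prod_{n\geq1}\Bigl(\frac{1-q^{pn}}{(1-q^n)^p}\Bigr)^{24k}=\Bigl(\frac{\Delta(q^p)}{\Delta(q)^p}\Bigr)^k.
\]

In $K$-theory we have $P(\beta^{12k})=U_{KU}\,\beta^{12kp}$; see \cite{At} and \cite[Chapter~VIII]{BMMS}. Applying $P$ to the equation $t^k=x^k\Delta(q)^k\beta^{12k}$ therefore yields
\[
(U_\sigma/U_{KU})\,x^{kp}\Delta(q)^{kp}=P(x)^kP(\Delta(q))^k.
\]
Now apply $\chi$. The result is $x^{kp}\Delta(q^p)^k=\psi(x)^k\Delta(q^p)^k$, so $\psi(x)^k=x^{kp}$.
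\end{proof}

\begin{corollary}\label{cor:log-zero}
For every prime $p$ we have $e_p\ob(\lambda,\Delta)=0$ in $\pi_0K$. For $p=2$, any extension $\MStringP_{576}\to K$ of $\sigma$ with $t^{24}\mapsto\pm\Delta^{24}$ has the sign $+$.
\end{corollary}
\begin{proof}
Over $A$, the map $\lambda$ has a tautological nullhomotopy inducing $t=x\Delta$. Hence $\ob(\lambda,\Delta)=-\partial x$ in $\cO(A)$. By the proposition $\theta(x^k)=0$ for some $k\geq1$, so $k\ell(x)=0$ by \eqref{eq:Rezk}. The first claim follows, since $\pi_0A$ is torsion free and contains $\pi_0K$.

For $p=2$, the only roots of unity in $\pi_0A$ are $\pm1$. So $z=x^{24}$ satisfies $\psi(z)=z^2$. This equation already holds in the subring $\pi_0L_{K(1)}(K\wedge_{\MString}\MStringP_{576})$, and it is preserved by $E_\infty$ maps to $K$. It fails for $z=-1$.
\end{proof}

\section{The strict Picard group of $\TMF$}\label{sec:TMF}
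We now prove that the logarithms detect $\cO(\TMF)$ up to a sign ambiguity. At odd primes this follows from \eqref{eq:discrepancy}. At $2$ some torsion remains, and we control it at the supersingular point.

\subsection{Homotopy groups}\label{subsec:homotopy}
We use the following standard facts \cite{Ba,Be,BR,MS}.
\begin{enumerate}
\item[(a)] The map $\pi_0\TMF\to\Z[j]$ is injective. Its image contains $j^{24}$, and it becomes an isomorphism after inverting $6$. Each $\pi_i\TMF$ is finitely generated over $\Z[j^{24}]$. The group $\pi_{576}\tmf$ is torsion free and contains $\Delta^{24}$, which is a unit in $\pi_*\TMF$.
\item[(b)] The groups $\pi_1\TMF$ and $\pi_2\TMF$ vanish after inverting $2$.
\item[(c)] We have $\pi_*\TMF_{(2)}[j^{-24}]\cong\pi_*KO\otimes\Z_{(2)}[j^{\pm1}]$.
\item[(d)] The group $\Pic(\TMF)$ is cyclic of order $576$, generated by $\Sigma\TMF$. The minimal period of $L_{K(2)}\TMF$ is $192$ for $p=2$ and $72$ for $p=3$.
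\end{enumerate}
In particular $(\pi_0\TMF)^\times=\{\pm1\}$, and Lemma~\ref{lem:arithmetic} applies to $\TMF$.

Fix $p$ and write
\[
T=\TMF^\wedge_p,\quad T_1=L_{K(1)}T,\quad T_2=L_{K(2)}T,\quad T_{12}=L_{K(1)}T_2,
\]
so that $T\simeq T_1\times_{T_{12}}T_2$. Let $h=j^{24}$ for $p\leq3$, and let $h$ be a monic lift of the supersingular polynomial for $p\geq5$. Then $T_1=T[h^{-1}]^\wedge_p$, $T_2=T^\wedge_{(p,h)}$ and $T_{12}=T_2[h^{-1}]^\wedge_p$. By finite generation, the homotopy groups of the four rings arise from $\pi_*\TMF_{(p)}$ by flat base change from $\Z_{(p)}[h]$ to
\[
\Z[h]^\wedge_p,\qquad\Z[h^{\pm1}]^\wedge_p,\qquad\Z_p[[h]],\qquad\Z((h))^\wedge_p.
\]
Facts (a)--(c) thus have the following consequences.

\begin{lemma}\label{lem:homotopy}
The maps $\pi_0T\to\pi_0T_2\to\pi_0T_{12}$ and $\pi_0T_1\to\Z((q))^\wedge_p$ are injective. For odd $p$, the groups $\pi_1$ and $\pi_2$ of $T_1$, $T_2$ and $T_{12}$ vanish. For $p=2$, the ring $\pi_0T_2$ is a subring of $\Z_2[[j]]$, and $T_1$ and $T_{12}$ are of real type with $\pi_0T_1=\Z[j^{\pm1}]^\wedge_2$ and $\pi_0T_{12}=\Z((j))^\wedge_2$. \qed
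\end{lemma}

\begin{proposition}\label{prop:up-to-torsion}
For odd $p$, the map $e_p\colon\cO(T)\to\pi_0T_1$ is injective and $\cU_1(T)=0$. For $p=2$, the kernel of $e_2$ is a torsion group.
\end{proposition}
\begin{proof}
Let $L=L_{K(1)\vee K(2)}\gl T$, and let $Z$ be the cofiber of $\ssl T\to L$. The map $e_p$ factors as
\[
\cO(T)\cong[\HZ,Z]\to\pi_0L\to\pi_0T_1.
\]
The kernel of the first arrow is built from subquotients of $H^s(\HZ;\pi_sZ)$ for $s\geq1$. By \eqref{eq:discrepancy} and \eqref{eq:HZ}, only $s=2$ and $s=3$ can contribute. So this kernel is killed by $4$, and it vanishes for odd $p$.

The fracture square for $L$ and the Bousfield--Kuhn equivalences express $L$ as a pullback $T_1\times_{T_{12}}T_2$ of spectra. Here $T_2\to T_{12}$ is the localization map; we do not need to know the other map. Since $\pi_0T_2\to\pi_0T_{12}$ is injective, the kernel of $\pi_0L\to\pi_0T_1$ is a quotient of $\pi_1T_{12}$. This group is killed by $2$, and it vanishes for odd $p$.

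Finally, let $p$ be odd. The pullback description and Lemma~\ref{lem:homotopy} give $\pi_1L=0$, and hence $\pi_1Z=0$. The group $\cU_1(T)=[\Sigma\HZ,Z]$ is built from $H^s(\HZ;\pi_{s+1}Z)$ for $0\leq s\leq3$, and all of these vanish.
\end{proof}

\subsection{The supersingular points}
Let $E$ be a Lubin--Tate spectrum of height $n\geq1$ over $\overline\F_p$. Burklund, Schlank and Yuan \cite[Section~8]{BSY} prove that
\begin{equation}\label{eq:BSY}
\tau_{\geq0}F(\HZ,\pic E)\simeq\Sigma H\overline\F_p^\times\vee\Sigma^{n+2}H\Z_p.
\end{equation}

\begin{proposition}\label{prop:supersingular}
Let $p$ be $2$ or $3$. Then $\cP(T_2)$ is a torsion group. Its $p$-primary part has order $8$ or $3$ respectively, and it maps injectively to $\Pic(T_2)$. For $p=2$, the group $\cU(T_2)$ is torsion, and $\cU_1(T_2)=[\Sigma\HZ,\ssl T_2]=0$.
\end{proposition}
\begin{proof}
There is a unique supersingular curve over $\overline\F_p$. It has a model over $\F_p$ whose automorphisms are all defined over $\F_{p^2}$. The automorphism group $G$ is $SL_2(\F_3)$ for $p=2$, and it has order $12$ for $p=3$. Let $E$ be the associated Lubin--Tate spectrum over $\overline\F_p$. The discrete group $\Gamma=G\rtimes\Z$ acts on $E$, with $\Z$ generated by Frobenius.

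The homotopy fixed points of the normal subgroup $2\Z$ form the Lubin--Tate spectrum over $\F_{p^2}$, because $1-\mathrm{Frob}^2$ is surjective on $\pi_*E$. Hence $E^{h\Gamma}\simeq T_2$ by the construction of $T_2$ in \cite{Be}. For every dualizable $T_2$-module $N$ we get $N\simeq(N\wedge_{T_2}E)^{h\Gamma}$. Consequently
\[
\Map(\HZ,\pic T_2)\to\Map(\HZ,\pic E)^{h\Gamma}
\]
is an inclusion of components. By \eqref{eq:BSY}, the group $\pi_i$ of the target is built from subquotients of
\[
H^{1-i}(\Gamma;\overline\F_p^\times)\qquad\text{and}\qquad H^{4-i}(\Gamma;\Z_p),
\]
for some action of $\Gamma$ on the coefficients. The first group is torsion prime to $p$, since $\Gamma$ is finitely generated.

A Sylow $p$-subgroup of $G$ is $Q_8$ or $C_3$, and it acts trivially on $\Z_p$. Indeed, $SL_2(\F_3)$ has no subgroup of index two, and $\Z_3^\times$ has no $3$-torsion. So $H^1(G;\Z_p)=H^3(G;\Z_p)=0$, and $H^4(G;\Z_p)$ embeds in $\Z/8$ or $\Z/3$. It follows that $H^4(\Gamma;\Z_p)$ embeds in $\Z/8$ or $\Z/3$ as well. Thus $\cP(T_2)$ is torsion, and its $p$-primary part has order at most $8$ or $3$.

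By (d), the image $\Sigma^{24}T_2$ of $\lambda$ in $\Pic(T_2)$ has order exactly $8$ or $3$. So the bound is attained and the $p$-primary part injects into $\Pic(T_2)$.

For $p=2$ we also have $H^2(G;\Z_2)=0$, so $H^2(\Gamma;\Z_2)=H^3(\Gamma;\Z_2)=0$. Taking $i=2$ gives $[\Sigma\HZ,\ssl T_2]=0$. Taking $i=1$ shows that $\cU(T_2)$ consists of elements of finite odd order. Its subgroup $\cU_1(T_2)$ is a $\Z_{(2)}$-module and therefore vanishes.
\end{proof}

\subsection{Gluing at the prime $2$}
Proposition~\ref{prop:real} identifies $\cU_1(T_1)$ with $\F_2[j^{\pm1}]/\wp$. This group has a basis consisting of $1$ and the $j^n$ with $n$ odd. The group $\cU_1(T_{12})=\F_2((j))/\wp$ has a basis consisting of $1$ and the $j^n$ with $n$ odd and negative, since $\wp$ is bijective on $j\F_2[[j]]$.

\begin{proposition}\label{prop:gluing}
For $p=2$, the map $\cO(T)\to\cO(T_2)$ is injective. The map $\cU_1(T)\to\cU_1(T_1)$ is injective, and its image is spanned by the $j^n$ with $n$ odd and positive.
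\end{proposition}
\begin{proof}
Since $\pi_0T\to\pi_0T_2$ is injective, the map $\pi_1T_1\oplus\pi_1T_2\to\pi_1T_{12}$ is onto. So the chromatic square remains cartesian after applying $\ssl$. Let $C$ be the common cofiber of $\ssl T\to\ssl T_2$ and $\ssl T_1\to\ssl T_{12}$.

The logarithms give a map $f\colon C\to T_{12}/T_1$ with $K(1)$-local target. The map $T_1\to T_{12}$ is injective on $\pi_0$ and $\pi_1$. By Proposition~\ref{prop:real}, it follows that $f$ is an isomorphism on $\pi_i$ for $i\geq2$, and that $\pi_1f$ is the operator $\wp$ on $\F_2((j))/\F_2[j^{\pm1}]$. This operator is surjective. Lemma~\ref{lem:formal} gives $[\HZ,C]=0$, which proves the first claim.

By Proposition~\ref{prop:supersingular}, the boundary map $[\Sigma\HZ,C]\to\cU_1(T)$ is an isomorphism. The kernel of $\wp$ is $\F_2$ for both $T_1$ and $T_{12}$, so $[\Sigma\HZ,\ssl T_1]\to[\Sigma\HZ,\ssl T_{12}]$ is bijective. Hence $[\Sigma\HZ,C]$ maps isomorphically onto the kernel of $\cU_1(T_1)\to\cU_1(T_{12})$. This kernel has the stated basis.
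\end{proof}

We can now assemble the local results.

\begin{theorem}\label{thm:detection}
The kernel of
\[
(e_p)_p\colon\cO(\TMF)\to\prod_p\pi_0L_{K(1)}\TMF
\]
is $\partial(\{\pm1\})$. In particular, the kernel of $\cP(\TMF)\to\Pic(\TMF)$ is torsion free.
\end{theorem}
\begin{proof}
The target is torsion free, so $\partial(-1)$ lies in the kernel. Conversely, let $o$ be in the kernel. By Proposition~\ref{prop:up-to-torsion}, its image vanishes at odd primes and is $2$-power torsion at $p=2$.

Let $o'$ be its image in $\cO(T_2)$ for $p=2$. The image of $o'$ in $\cP(T_2)$ is $2$-power torsion and has trivial underlying module. It is therefore zero by Proposition~\ref{prop:supersingular}. By \eqref{eq:exact} we get $o'=\partial x$ for a unit $x\in\pi_0T_2$. Since $o'$ is torsion, some power of $x$ comes from the torsion group $\cU(T_2)$. So $x$ is a root of unity in $\Z_2[[j]]$, that is, $x=\pm1$.

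Now $o-\partial x$ is defined over $\TMF$. It vanishes at $2$ by Proposition~\ref{prop:gluing}. It also vanishes at each odd prime $p$, because $\partial(-1)$ is $2$-torsion and $\cO(\TMF^\wedge_p)$ is a $\Z_{(p)}$-module. Lemma~\ref{lem:arithmetic} gives $o=\partial x$. The last claim follows from \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An extension to $\MStringP_d$ produces a unit of degree $d$, so $576\mid d$ by (d).

For the converse it suffices to treat $d=576$. Consider $o=\ob(24\lambda,\Delta^{24})$ in $\cO(\TMF)$. Its image over $K=KU((q))^\wedge_p$ is $24\ob(\lambda,\Delta)$. By Corollary~\ref{cor:log-zero} and the injectivity of $q$-expansion in Lemma~\ref{lem:homotopy}, we have $e_p(o)=0$ for all $p$. Theorem~\ref{thm:detection} shows that $\ob(24\lambda,\pm\Delta^{24})=0$ for some choice of sign. An extension therefore exists by Proposition~\ref{prop:lambda}.

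The only units of degree $576$ are $\pm\Delta^{24}$, and Corollary~\ref{cor:log-zero} excludes the negative sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
If $24\mid d$, then $(d/24)\lambda$ is an $E_\infty^d$ structure. Conversely, suppose that $\Sigma^d\TMF$ underlies a strict Picard element. By Proposition~\ref{prop:supersingular}, the order of $\Sigma^dT_2$ in $\Pic(T_2)$ is not divisible by $16$ when $p=2$, and not by $9$ when $p=3$. The periods $192$ and $72$ in (d) then force $8\mid d$ and $3\mid d$. This proves (1).

We have $24\lambda=0$ by Theorem~\ref{thm:main}, and $\Sigma^{24}\TMF$ has order $24$ in $\Pic(\TMF)$. So $\lambda$ has order $24$. If $\mu\in\cP(\TMF)$ is torsion, then (1) and (d) provide an integer $k$ such that $\mu-k\lambda$ has trivial underlying module. Theorem~\ref{thm:detection} gives $\mu=k\lambda$, which proves (2).

A strict unit $v$ satisfies $\psi(v)=v^2$ after $K(1)$-localization at $2$, so its underlying unit cannot be $-1$. Hence $\cU(\TMF)=\cU_1(\TMF)$. Part (3) now follows from Lemma~\ref{lem:arithmetic} and Propositions~\ref{prop:up-to-torsion} and~\ref{prop:gluing}.
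\end{proof}

\section{Extension over the cusp}\label{sec:cusp}
To pass to $\tmf$ we glue along the square \eqref{eq:cusp-square}. Write $B=KO[[q]]$ and $B'=KO((q))$. Both rings satisfy the hypotheses of Lemma~\ref{lem:arithmetic}, and their $p$-completions are of real type.

\begin{lemma}\label{lem:cusp-units}
The map $\cU_1(\TMF)\oplus\cU_1(B)\to\cU_1(B')$ is an isomorphism.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:arithmetic} and Proposition~\ref{prop:real}, the group $\cU_1(B)=\F_2[[q]]/\wp$ has basis $1$. The group $\cU_1(B')=\F_2((q))/\wp$ has a basis consisting of $1$ and the $q^{-n}$ with $n$ odd and positive. The basis element $j^n$ of $\cU_1(\TMF)$ maps to its $q$-expansion, which is $q^{-n}$ plus terms with poles of smaller order. So the map is given by a unitriangular matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connective}]
Put $M=\MStringP_{576}$, and let $M^{\geq0}$ be its non-negative part. The class $\Delta/q$ is a unit in $\pi_{24}B$. We have $\ell(q)=0$, since $\theta(q)=0$. Corollary~\ref{cor:log-zero} therefore shows that $e_p\ob(\lambda,\Delta/q)=0$ in $\Z_p[[q]]$ for every $p$. By Proposition~\ref{prop:real} and Lemma~\ref{lem:arithmetic}, the class $\ob(\lambda,\Delta/q)\in\cO(B)$ is killed by $2$, and hence by $24$. So $\sigma$ has an extension
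\[
f\colon M\to B,\qquad t^{24}\mapsto\Delta^{24}q^{-24}.
\]

Let $g\colon M\to\TMF$ be an extension as in Theorem~\ref{thm:main}. Over $B'$, the element $q^{24}$ is a strict unit, and we can form the twist $q^{24}\cdot f$ as in \eqref{eq:twist}. The extensions $g$ and $q^{24}\cdot f$ agree on $t^{24}$, so over $B'$ they differ by an element of $\cU_1(B')$. By Lemma~\ref{lem:cusp-units}, we may twist $g$ by an element of $\cU_1(\TMF)$, and $f$ by an element of $\cU_1(B)$, so that $g$ and $q^{24}\cdot f$ become homotopic as maps of $E_\infty$ $\MString$-algebras $M\to B'$.

The diagonal restricts to a map $M^{\geq0}\to M^{\geq0}\wedge\N_+$, and $q^{24}$ is defined by an $E_\infty$ map $\Sigma^\infty_+\N\to B$. Hence the restriction of $q^{24}\cdot f$ to $M^{\geq0}$ lifts to $B$. By \eqref{eq:cusp-square}, this lift and $g$ together define a map of $E_\infty$ $\MString$-algebras $M^{\geq0}\to\Tmf$. It lifts to $\tmf$ because $M^{\geq0}$ is connective. The image of $t^{24}$ becomes $\Delta^{24}$ in $\pi_{576}\TMF$. Since $\pi_{576}\tmf$ is torsion free, that image is $\Delta^{24}$.
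\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
Let $M_k$ be the non-negative part of $\MStringP_{576k}$. It is an $\N$-graded $E_\infty$ ring, so the projection $M_k\to\MString$ onto its degree zero part is an $E_\infty$ map. As an $M_k$-module, the target is the cofiber of multiplication by $t^{24k}$. Restricting the map of Theorem~\ref{thm:connective} to $M_k$, we obtain an $E_\infty$ $\tmf$-algebra
\[
\tmf\wedge_{M_k}\MString\simeq\tmf/\Delta^{24k}.
\]

For the second claim, note that $\MStringP_{24}$ is a free $\MStringP_{576}$-module on $1,t,\dots,t^{23}$. The algebra $\TMF\wedge_{\MStringP_{576}}\MStringP_{24}$ therefore has the stated homotopy ring.
\end{proof}

\end{document}
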